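\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\calclayout

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\rmIm}{\mathrm{Im}\,}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
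\numberwithin{equation}{section}

\title[Infinite multiple SLE and the Laguerre--P\'olya class]{Multiple SLE with infinitely many curves and the Laguerre--P\'olya class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study multiple Schramm--Loewner evolutions (SLEs) with infinitely many curves for $\kappa\in(0,4]$.
The curves start at prescribed real points $x_k$, tend to infinity, and are only required to satisfy the Gibbs property of the finite multiple SLE driven by Dyson's Brownian motions.
We determine all such ensembles, with no assumption of stationarity, growth or local finiteness of the curves.
When the points are unbounded in both directions, an ensemble exists if and only if $\sum_k x_k^{-2}<\infty$, and it is then never unique.
The extremal ensembles form a two-parameter family, in bijection with the entire functions $E$ of the Laguerre--P\'olya class whose zeros are the $x_k$, and they consist of flow lines of the Gaussian free field with mean $-\frac{2}{\sqrt{\kappa}}\arg E$.
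For points on a half line, the criterion is $\sum_k x_k^{-1}<\infty$ and there is one parameter.
Finite multiple SLEs converge exactly when the polynomials vanishing at their starting points do.
Finally, when $E$ has no Gaussian factor, we show that the curves generate a Loewner chain driven by infinitely many Dyson's Brownian motions.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Backgrounds}
Schramm--Loewner evolution (SLE) \cite{Sch00} describes one interface of a planar critical system, and multiple SLE describes finitely many of them \cite{Car03,BBK05,Dub07}.
Our curves live in the upper half plane $\bH$, start at distinct real points $y_1<\dots<y_N$, and share the target $\infty$.
They are produced by the multiple Loewner equation
\begin{equation}
\label{eq:loewner}
	\frac{d}{dt}g_t(z)=\sum_{j}\frac{2}{g_t(z)-X^{(j)}_t},\quad g_0(z)=z,
\end{equation}
driven by the following time change of Dyson's Brownian motions of parameter $\beta=8/\kappa$:
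\begin{equation}
\label{eq:dyson}
	dX^{(k)}_t=\sqrt{\kappa}\,dB^{(k)}_t+\sum_{j\neq k}\frac{4\,dt}{X^{(k)}_t-X^{(j)}_t},\quad X^{(k)}_0=y_k.
\end{equation}
Katori and Koshida \cite{KK21} proved for $\kappa\in(0,8]$ that this chain is generated by $N$ transient curves.
They did so by identifying the curves with flow lines, in the sense of \cite{Dub09,MS16a}, of the Gaussian free field (GFF)
\begin{equation}
\label{eq:finiteGFF}
	H-\frac{2}{\sqrt{\kappa}}\sum_{j}\arg(\cdot-y_j),
\end{equation}
where $H$ has zero boundary values.
Throughout this paper we fix $\kappa\in(0,4]$, so that the curves are simple and disjoint.
We call their law, and its conformal images in other domains, the \emph{finite multiple SLE}.

This law has a Gibbs property: given all the curves outside a block of consecutive indices, those in the block form the finite multiple SLE in the domain left to them.
For finitely many curves, resampling properties of this kind lead to uniqueness theorems \cite{MS16b,BPW21}.

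What happens at $N=\infty$?
The question has been studied in the hydrodynamic regime \cite{dMS16,HK18,CLM23}, where the starting points are crowded into a bounded set and the limit is a deterministic Loewner chain in which no individual curve survives.
For the driving processes there is also a microscopic theory, that of infinitely many Dyson's Brownian motions \cite{KT10,Osa12,Tsa16}.
Our aim is the microscopic theory for the curves.
We ask from which infinite sets of points a multiple SLE can be started, and how many such SLEs there are.

\subsection{Problem setting}
Let $I$ be $\bZ$ or $\bN=\{1,2,\dots\}$, and let $\boldsymbol{x}=(x_k)_{k\in I}$ be a strictly increasing real sequence without finite accumulation points.
After a translation, we assume that $x_k>0$ for $k\geq1$ and $x_k<0$ for $k\leq0$.
A \emph{ray} from $x\in\bR$ is a simple curve from $x$ to $\infty$ that lies in $\bH$ except for its endpoints.
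For disjoint rays $\eta_k$ from $x_k$ and for $l<m$, we write $D_{l,m}$ for the domain between $\eta_l$ and $\eta_m$.
If $I=\bN$, we put $\eta_l=\emptyset$ for $l\leq 0$, and $D_{l,m}$ is then the domain to the left of $\eta_m$.

\begin{defn}
\label{defn:gibbs}
An \emph{infinite SLE from $\boldsymbol{x}$} is a probability law on families $(\eta_k)_{k\in I}$ of disjoint rays, $\eta_k$ starting at $x_k$, with the following property.
For all $l<m$, conditionally on the $\eta_j$ with $j\notin(l,m)$, the curves $(\eta_k)_{l<k<m}$ form the finite multiple SLE in $D_{l,m}$ from $(x_k)_{l<k<m}$ to $\infty$.
\end{defn}

This is the usual definition of a Gibbs measure \cite{Geo11}.
It does not forbid infinitely many curves to accumulate in a bounded region, or to leave a part of $\bH$ unvisited behind them.

We now introduce a set $\cL(\boldsymbol{x})$ of entire functions.
If $I=\bZ$ and $\sum_k x_k^{-2}<\infty$, it consists of the functions
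\begin{equation}
\label{eq:LP}
	E(z)=e^{-az^2+bz}\prod_{k\in\bZ}\Big(1-\frac{z}{x_k}\Big)e^{z/x_k},\quad a\geq0,\quad b\in\bR.
\end{equation}
If $I=\bN$ and $\sum_k x_k^{-1}<\infty$, it consists of the functions
\begin{equation}
\label{eq:LPplus}
	E(z)=e^{-cz}\prod_{k\in\bN}\Big(1-\frac{z}{x_k}\Big),\quad c\geq0.
\end{equation}
If the relevant series diverges, $\cL(\boldsymbol{x})$ is empty.
These are the two classical Laguerre--P\'olya classes, restricted to functions with zero set $\boldsymbol{x}$.
To $E\in\cL(\boldsymbol{x})$ we attach the field
\begin{equation*}
	h_E=H-\frac{2}{\sqrt{\kappa}}\,\rmIm\log E,
\end{equation*}
where the logarithm is continuous in $\bH$ and vanishes at $0$.
The flow line of $h_E-(2k-1)\pi/\sqrt{\kappa}$ from $x_k$ is defined by local absolute continuity (Sect.~\ref{sect:construction}).
We denote it by $\eta_k$ and write $\bP_E$ for the joint law of these curves.
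Our main result is the following.

\begin{thm}
\label{thm:main}
Let $\kappa\in(0,4]$.
\begin{enumerate}
\item An infinite SLE from $\boldsymbol{x}$ exists if and only if $\sum_k x_k^{-2}<\infty$ when $I=\bZ$, and if and only if $\sum_k x_k^{-1}<\infty$ when $I=\bN$.
\item The map $\nu\mapsto\int\bP_E\,\nu(dE)$ is a bijection from the probability measures on $\cL(\boldsymbol{x})$ onto the infinite SLEs from $\boldsymbol{x}$.
In particular, the extremal infinite SLEs are exactly the laws $\bP_E$, $E\in\cL(\boldsymbol{x})$. They are mutually singular.
\item Under every infinite SLE, almost surely, each bounded set meets only finitely many curves.
\end{enumerate}
\end{thm}

Thus there are infinite SLEs from the set of all integers, but none from the positive integers.
The parameters $a$, $b$, $c$ do not affect the boundary values of $h_E$.
They record the pressure exerted by curves whose starting points have gone to infinity, as the next theorem shows.

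An \emph{approximating sequence} is a sequence of polynomials $P_n$ with $P_n(0)=1$ and simple real zeros, all positive if $I=\bN$, such that for every $R$ and all large $n$ the zeros of $P_n$ in $[-R,R]$ are the $x_k$ in this interval.
Let $\mathsf{P}_n$ be the finite multiple SLE from the zeros of $P_n$, indexed so that the first positive zero has index $1$.
Curves are compared in the uniform spherical metric modulo reparametrization, and families of curves in the product topology.

\begin{thm}
\label{thm:limit}
The laws $\mathsf{P}_n$ converge weakly to a law on families of disjoint rays if and only if $P_n$ converges locally uniformly.
In that case $E=\lim_n P_n$ belongs to $\cL(\boldsymbol{x})$ and the limit is $\bP_E$.
\end{thm}

\begin{cor}
\label{cor:lattice}
Let $x_k=k-\frac12$, $k\in\bZ$.
The infinite SLEs invariant under the translation by $1$ are the mixtures of the $\bP_E$ with $E(z)=e^{bz}\cos\pi z$, $b\in\bR$.
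For $\lambda>0$, the finite multiple SLE from $(x_k)_{-n<k\leq\lambda n}$ converges to the one with $b=-\log\lambda$.
\end{cor}

Finally, we return to the dynamics.
If $E_t$ is a polynomial with zeros $X^{(k)}_t$, then \eqref{eq:loewner} and \eqref{eq:dyson} read
\begin{equation}
\label{eq:infinite}
	\frac{d}{dt}g_t(z)=2\,\frac{E_t'}{E_t}(g_t(z)),\qquad
	dX^{(k)}_t=\sqrt{\kappa}\,dB^{(k)}_t+2\,\frac{E_t''}{E_t'}(X^{(k)}_t)\,dt,
\end{equation}
and in this form they make sense for entire functions.

\begin{thm}
\label{thm:dyson}
Let $P_n\to E$ be an approximating sequence, and assume $a=0$ if $I=\bZ$.
Start \eqref{eq:dyson} from the zeros of $P_n$, and let $P_{n,t}$ be the polynomial with zeros $X^{(k)}_t$ and the same leading coefficient as $P_n$.
The joint laws of $(P_{n,t})_{t\geq0}$, the particles, the Brownian motions and the curves are tight.
Every limit point $\big((E_t),(X^{(k)}_t),(B^{(k)}_t),(\eta_k)\big)$ has the following properties.
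\begin{enumerate}
\item The function $E_t$ is a Laguerre--P\'olya function without Gaussian factor, and $E_0=E$.
Its zeros are the points $X^{(k)}_t$, $k\in I$, which never collide and solve the stochastic equation in \eqref{eq:infinite}.
\item The curves have law $\bP_E$.
There are finite, continuous, non-decreasing functions $s_k$ such that the solution $g_t$ of the Loewner equation in \eqref{eq:infinite} maps $\bH\setminus\bigcup_{k}\eta_k(0,s_k(t)]$ conformally onto $\bH$ and sends $\eta_k(s_k(t))$ to $X^{(k)}_t$.
\end{enumerate}
\end{thm}

\subsection{Strategy}
Up to a constant, the mean of \eqref{eq:finiteGFF} is $-\frac{2}{\sqrt{\kappa}}\rmIm\log P$, where $P$ is the polynomial vanishing at the starting points.
When some curves are revealed, the conditional mean has the same form with a new polynomial, and it differs from the old one by a quantity whose variance is bounded \emph{independently of the number of curves}.
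On the other hand, the second derivative of $-\log P$ at a real point is a sum of positive terms, one for each curve, and a bound on the first two derivatives makes a family of real-rooted polynomials compact.
The proof combines these two facts in two steps.
\begin{description}
\item[{\it Step 1}] Construct an infinite SLE from each $E\in\cL(\boldsymbol{x})$.
\item[{\it Step 2}] Read off a function $E$ from the remote curves of an arbitrary infinite SLE, and show that it determines the law.
\end{description}

\subsubsection*{Step 1}
The flow lines of $h_E$ are easily defined up to their exit from a disc.
The difficulty is global. We must show that they do not come back from far away, and that no trace of the unbounded function $\rmIm\log E$ remains in the domain between two of them.

\begin{prop}
\label{prop:construction}
For every $E\in\cL(\boldsymbol{x})$, the law $\bP_E$ is an infinite SLE from $\boldsymbol{x}$, and it depends measurably on $E$.
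If $P_n\to E$ is an approximating sequence, then $\mathsf{P}_n\to\bP_E$ weakly.
\end{prop}

\subsubsection*{Step 2}
Given the curves, let $\phi_m\colon D_{-m,m}\to\bH$ be the conformal map with $\phi_m(0)=0$, $\phi_m'(0)=1$ and $\phi_m(\infty)=\infty$, and put
\begin{equation*}
	Q_m(w)=\prod_{k\in I,\,|k|<m}\Big(1-\frac{w}{\phi_m(x_k)}\Big),\quad m\geq 1.
\end{equation*}

\begin{lem}
\label{lem:readoff}
Under any infinite SLE from $\boldsymbol{x}$, almost surely each bounded set meets only finitely many curves, and $Q_m$ converges in probability, locally uniformly, to a random element $\widehat{E}$ of $\cL(\boldsymbol{x})$.
The law of the curves is $\int\bP_E\,\nu(dE)$, where $\nu$ is the law of $\widehat{E}$.
\end{lem}

\begin{lem}
\label{lem:identify}
Under $\bP_E$, we have $\widehat{E}=E$ almost surely.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition~\ref{prop:construction} and Lemma~\ref{lem:readoff}, an infinite SLE exists if and only if $\cL(\boldsymbol{x})\neq\emptyset$, which is (1).
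The condition in Definition~\ref{defn:gibbs} is preserved by mixtures, so the map in (2) is well defined, and Lemma~\ref{lem:readoff} shows that it is onto.
By Lemma~\ref{lem:identify}, the law of $Q_m$ under $\int\bP_E\,\nu(dE)$ converges to $\nu$, so the map is injective.
The same lemma gives mutual singularity.
Part (3) is contained in Lemma~\ref{lem:readoff}.
\end{proof}

We add some comments on related work and on what is left open.
Classifying extremal measures through the limits of finite systems is a standard scheme \cite{Geo11,OV96}.
It is striking that the answer here is already familiar in random matrix theory: Laguerre--P\'olya functions also parametrize the ergodic unitarily invariant measures on infinite Hermitian matrices \cite{OV96} and their analogues for general $\beta$ \cite{AN21}.
Entire functions were used to describe infinite particle dynamics in \cite{KT10,AM24}.
For $\kappa=4$, level lines with general boundary values on the real line were constructed in \cite{PW17}.
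The proof of Theorem~\ref{thm:dyson} uses the method of characteristics for Dyson's model, as in \cite{HL19}.

We do not treat $\kappa>4$, where neighbouring curves touch.
Theorem~\ref{thm:dyson} does not cover $a>0$, and it does not assert uniqueness for the infinite system \eqref{eq:infinite}. It is the law of the curves that is shown to be the same for all limit points.

\subsection*{Organization}
Sect.~\ref{sect:prelim} collects the facts we need about entire functions and finitely many flow lines.
Sect.~\ref{sect:flow} contains the main estimates and the proof of Proposition~\ref{prop:construction}.
In Sect.~\ref{sect:lemmas} we prove Lemmas~\ref{lem:readoff} and \ref{lem:identify}, and deduce Theorem~\ref{thm:limit} and Corollary~\ref{cor:lattice}.
Theorem~\ref{thm:dyson} is proved in Sect.~\ref{sect:dyson}.

\section{Preliminaries}
\label{sect:prelim}
We write $\bD_R=\{|z|<R\}$ and $\bD_R^+=\bD_R\cap\bH$, and $\cX$ for the space of curves in $\ol{\bH}\cup\{\infty\}$ with the metric described above.
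Single curves are parametrized by half-plane capacity.
Unless stated otherwise, constants $C$ depend only on $\kappa$.

\subsection{Complex analysis}
For an entire function $P$ with $P(0)=1$, put $p_1(P)=-(\log P)'(0)$ and $p_2(P)=-(\log P)''(0)$.
If $P$ is a polynomial with real zeros $y_j$, then $p_1=\sum_j y_j^{-1}$ and $p_2=\sum_j y_j^{-2}$.
The inequality $|1-u|\leq\exp(-\mathrm{Re}\,u+|u|^2/2)$ gives
\begin{equation}
\label{eq:normal}
	|P(z)|\leq\exp\big(|p_1||z|+p_2|z|^2/2\big),
\end{equation}
so real-rooted polynomials with bounded $p_1$ and $p_2$ form a normal family.

We use the theorems of Laguerre and P\'olya \cite[Chapter~VIII]{Lev80} in the following form.
Suppose that polynomials with real zeros, all positive if $I=\bN$, converge locally uniformly to a function $E$ with $E(0)=1$ whose zeros are simple and are exactly the $x_k$.
Then $E\in\cL(\boldsymbol{x})$.
An element of $\cL(\boldsymbol{x})$ is determined by $p_1$ and $p_2$.
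Conversely, every $E\in\cL(\boldsymbol{x})$ is the limit of an approximating sequence.
Indeed, one truncates the product, replaces the exponential factor $e^{-az^2+b'z}$ by $(1-az^2/L)^L(1+b'z/L)^L$, or $e^{-cz}$ by $(1-cz/L)^L$, with $L$ large, and separates the multiple zeros by a small perturbation.

A \emph{configuration} $\cC$ consists of a simply connected domain $D\subset\bH$ containing some $\bD_r^+$, a target prime end at $\infty$, and finitely many further marked prime ends $y_j\neq0$.
Let $\phi\colon D\to\bH$ be conformal with $\phi(0)=0$, $\phi'(0)=1$ and $\phi(\infty)=\infty$.
We set
\begin{equation*}
	P_\cC(w)=\prod_j\Big(1-\frac{w}{\phi(y_j)}\Big),\qquad
	F_\cC=\log(P_\cC\circ\phi)+\mu\log\phi',\qquad \mu=1-\frac{\kappa}{4},
\end{equation*}
with $F_\cC(0)=0$.
If $\bD_R^+\subset D$, then $\phi$ extends by reflection to a univalent function on $\bD_R$.
Hence, if two configurations contain $\bD_R^+$ and have the same marked points in $\bD_R$, the difference of their functions $F$ is holomorphic in $\bD_R$ and real on $(-R,R)$.
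With $p_i=p_i(P_\cC)$, we have
\begin{equation}
\label{eq:jets}
\begin{aligned}
	F_\cC'(0)&=-p_1+\mu\phi''(0),\\
	F_\cC''(0)&=-p_2-p_1\phi''(0)+\mu\big(\phi'''(0)-\phi''(0)^2\big).
\end{aligned}
\end{equation}
The coefficient bounds for univalent functions give $|\phi''(0)|\leq C/R$ and $|\phi'''(0)|\leq C/R^2$.
In terms of the seminorm $\|F\|_R=R|F'(0)|+R^2|F''(0)|$, we obtain
\begin{equation}
\label{eq:pbound}
	R|p_1|+R^2p_2\leq C\big(1+\|F_\cC\|_R\big)\quad\text{whenever }\bD_R^+\subset D.
\end{equation}

We also need Rad\'o's theorem \cite[Theorem~2.11]{Pom92}: if Jordan curves on the sphere converge uniformly to a Jordan curve, then the normalized Riemann maps converge uniformly on the closed disc.
The domains $D_{l,m}$ are Jordan domains on the sphere.
Their uniformizing maps, and the images of the marked points, therefore depend continuously on the pair of disjoint rays $(\eta_l,\eta_m)$.

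\subsection{GFF terminology}
Let $H_D$ be the zero-boundary GFF on $D$, normalized as in \cite{KK21,MS16a}.
The variance $V_D(\varphi)$ of $(H_D,\varphi)$ increases with $D$.
The \emph{GFF on a configuration} $\cC$ is
\begin{equation*}
	h_\cC=H_D-\frac{2}{\sqrt{\kappa}}\,\rmIm F_\cC .
\end{equation*}
For $D=\bH$, this is \eqref{eq:finiteGFF} up to a constant.
For other domains it is obtained by the coordinate change of \cite{MS16a}, since $2\mu/\sqrt{\kappa}$ equals $\chi=2/\sqrt{\kappa}-\sqrt{\kappa}/2$.

By an SLE$(\kappa;2,\dots,2)$ we mean the Loewner chain of a single curve whose driving function satisfies
\begin{equation}
\label{eq:single}
	dW_t=\sqrt{\kappa}\,dB_t+\sum_j\frac{2\,dt}{W_t-V^j_t},\qquad V^j_t=g_t(V^j_0).
\end{equation}
The finitely many force points $V^j_0$ differ from $W_0$ but may coincide with each other.
The following facts are known.
We refer to \cite[Theorems~1.1--1.3 and 1.5, Proposition~3.4, Sections~6 and 7]{MS16a}, to \cite{SS13,WW17} for $\kappa=4$, and to \cite{KK21} for the identification with \eqref{eq:loewner}.

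\begin{prop}
\label{prop:known}
An SLE$(\kappa;2,\dots,2)$ is almost surely a ray.
The finite multiple SLE $(\gamma_j)$ in a configuration $\cC$ is a measurable function of $h_\cC$, namely the family of its flow lines, and it has the following properties.
\begin{enumerate}
\item In the coordinate of $\bH$, each $\gamma_k$ is an SLE$(\kappa;2,\dots,2)$ with force points at the other marked points.
Given $\gamma_k$ up to a finite stopping time, the field in the slit domain is the GFF on the configuration in which $y_k$ is replaced by the tip.
\item Given the $\gamma_j$ with $j\notin(l,m)$, the other curves form the finite multiple SLE in $D_{l,m}$.
If $y_l<0<y_m$, the field in $D_{l,m}$ is conditionally the GFF on $(D_{l,m};(y_j)_{l<j<m})$.
\item Consider all configurations that contain $\bD_{3R}^+$ and have given marked points in $\bD_{3R}$.
The restrictions of their fields to $\bD_{2R}^+$ are mutually absolutely continuous.
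The curves that start in $\bD_R$, stopped on leaving $\bD_R$, are given by one and the same measurable function of this restriction.
\end{enumerate}
\end{prop}

We refer to the curves in (3) as the \emph{$R$-stopped curves}.
For a family of disjoint rays from $\boldsymbol{x}$, we denote by $F_m$ the function $F_\cC$ of the configuration $(D_{-m,m};(x_k)_{|k|<m})$, whose polynomial is $Q_m$.
We also define the event
\begin{equation*}
	\cA_{m,R}=\big\{\text{the curves with indices $m$ and $-m$ do not meet }\ol{\bD_R}\big\}.
\end{equation*}
It is an open condition on the curves, it increases with $m$, and it implies $\bD_R^+\subset D_{-m,m}$.

\section{Flow lines of the Gaussian free field with mean $\arg E$}
\label{sect:flow}
\subsection{Estimates independent of the number of curves}

\begin{lem}
\label{lem:variance}
Let $h$ be the GFF on a configuration $\cC$ with domain $D$.
Let $\cG$ be a $\sigma$-algebra and $\cA\in\cG$.
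Suppose that on $\cA$ there is a $\cG$-measurable configuration $\wt{\cC}$, with domain $\bD_R^+\subset\wt{D}\subset D$ and the same marked points in $\bD_R$, such that $h|_{\wt{D}}$ given $\cG$ is the GFF on $\wt{\cC}$.
Then, for $r\leq R$,
\begin{equation*}
	\bE\big[\mathbf{1}_{\cA}\|F_{\wt{\cC}}-F_\cC\|_r^2\big]\leq C\big(\bP(\cA^{\mathrm c})+\omega(r/R)\big),
\end{equation*}
where $\omega$ is a fixed bounded function with $\omega(0+)=0$.
\end{lem}
\begin{proof}
By scaling, assume $r=1$.
For $i=1,2$, let $\varphi_i(z)=\varrho_i(|z|)\sin(i\arg z)$ with $\varrho_i\in C_0^\infty((0,1))$.
By the orthogonality of sines, $\varrho_i$ can be chosen so that $\int_{\bH}\varphi_i\,\rmIm f=f^{(i)}(0)$ for every $f$ holomorphic in $\bD_1$ and real on $(-1,1)$.
The variable $(h,\varphi_i)$ has variance $V_D(\varphi_i)$.
On $\cA$, its conditional variance is $V_{\wt{D}}(\varphi_i)$, and its conditional mean differs from its mean by $-\frac{2}{\sqrt{\kappa}}(F_{\wt{\cC}}-F_\cC)^{(i)}(0)$.
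Therefore
\begin{equation*}
	\frac{4}{\kappa}\,\bE\Big[\mathbf{1}_\cA\big|(F_{\wt{\cC}}-F_\cC)^{(i)}(0)\big|^2\Big]
	\leq V_D(\varphi_i)-\bE\big[\mathbf{1}_\cA V_{\wt{D}}(\varphi_i)\big]
	\leq V_{\bH}(\varphi_i)-\bP(\cA)V_{\bD_R^+}(\varphi_i).
\end{equation*}
Since $V_{\bD_R^+}(\varphi_i)\uparrow V_\bH(\varphi_i)<\infty$ as $R\to\infty$, the claim follows.
\end{proof}

The next lemma says that a curve of large index cannot come near the origin, because it would have to bring all the intermediate marked points with it.

\begin{lem}
\label{lem:far}
Let $(\gamma_j)$ be the finite multiple SLE in $\bH$ from the zeros $y_j$ of a polynomial $P$ with $P(0)=1$, indexed so that $y_1$ is the first positive zero.
For $|m|\geq2$ and $R>0$,
\begin{equation*}
	\bP\big(\gamma_m\cap\ol{\bD_R}\neq\emptyset\big)\leq\frac{C\,(1+\|\log P\|_R)}{|m|-1}.
\end{equation*}
\end{lem}
\begin{proof}
We treat $m\geq2$, the other case being symmetric.
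If $y_m\leq R$, then $\|\log P\|_R\geq R^2p_2(P)\geq m$, and there is nothing to prove.
Otherwise, let $\tau$ be the hitting time of $\ol{\bD_R}$, fix $T<\infty$, and put $K=\gamma_m[0,\tau\wedge T]$.
Let $\wt{\cC}$ be the configuration in $\bH\setminus K$ of Proposition~\ref{prop:known}~(1), and let $\phi$ be its uniformizing map.
By Lemma~\ref{lem:variance} and \eqref{eq:pbound},
\begin{equation}
\label{eq:far}
	\bE\big[R^2p_2(P_{\wt{\cC}})\big]\leq C(1+\|\log P\|_R).
\end{equation}

Let $K^*$ be the reflection of $K$ in $\bR$.
The map $\phi$ extends to a conformal map from $\Omega=\bC\setminus(K\cup K^*\cup[y_m,\infty))$ onto $\bC\setminus[\alpha,\infty)$ for some $\alpha>0$, and $0<\phi(y_j)<\alpha$ for $1\leq j<m$.
As $\phi'(0)=1$, the conformal radius of $\Omega$ at $0$ is $4\alpha$.
On $\{\tau\leq T\}$, it is at most $4R$ by Koebe's theorem.
Hence $\alpha\leq R$ and $R^2p_2(P_{\wt{\cC}})\geq m-1$ on this event.
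Insert this in \eqref{eq:far} and let $T\to\infty$.
\end{proof}

\subsection{Estimates for a bounded number of curves}
Here the number of force points is bounded, but their positions are arbitrary.

\begin{lem}
\label{lem:boundary}
For all $N$ and $\varepsilon>0$ there is $\delta>0$ such that every SLE$(\kappa;2,\dots,2)$ curve $\gamma$ with fewer than $N$ force points satisfies
\begin{equation*}
	\bP\big(\dist(x,\gamma)\leq\delta|x-W_0|\big)\leq\varepsilon,\quad x\in\bR\setminus\{W_0\}.
\end{equation*}
\end{lem}
\begin{proof}
By symmetry and scaling, assume $W_0=0$ and $x=1$.
Put $Y_t=g_t(1)-W_t$ and
\begin{equation*}
	A_t=\frac{g_t'(1)}{Y_t},\qquad
	\Lambda_t=A_t+\sum_{j:\,V_0^j<0}\frac{g_t'(1)}{g_t(1)-V^j_t}.
\end{equation*}
Then $A_t\leq\Lambda_t\leq NA_t$ and $A_0=1$.
It\^o's formula and \eqref{eq:single} give
\begin{equation*}
	d\Lambda_t=\sqrt{\kappa}\,\frac{A_t}{Y_t}\,dB_t-\frac{g_t'(1)}{Y_t^2}\Big(\frac{4-\kappa}{Y_t}+\sum_{j:\,V^j_0>0}\frac{2}{V^j_t-W_t}\Big)dt .
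\end{equation*}
Thus $\Lambda$ is a positive supermartingale, and $\bP(\sup_t\Lambda_t\geq L)\leq N/L$.
Moreover, the drift of $\Lambda^{1/2}$ is at most $-\frac{\kappa}{8N^2}\Lambda^{1/2}Y^{-2}$, so that
\begin{equation*}
	\bE\int_0^\infty\Lambda_t^{1/2}Y_t^{-2}\,dt\leq 8N^{5/2}/\kappa .
\end{equation*}
Consequently, $S=\sup_tA_t$ and $J=\int_0^\infty A_tY_t^{-2}dt$ are tight, uniformly in the force points.

Let $O_t=g_t(0+)$ and $Z_t=g_t'(1)/(g_t(1)-O_t)$.
Koebe's theorem, applied after reflection, gives $\dist(1,\gamma[0,t])\geq1/Z_t$.
We have $Z_0=1\leq S$ and, for $t>0$,
\begin{equation*}
	\frac{dZ_t}{dt}=\frac{2A_t}{Y_t(O_t-W_t)}=\frac{2A_t}{Y_t^2}\Big(1-\frac{A_t}{Z_t}\Big)^{-1}.
\end{equation*}
The last factor is at most $2$ when $Z_t\geq2S$.
Hence $\sup_tZ_t\leq2S+4J$, which proves the lemma.
\end{proof}

\begin{lem}
\label{lem:continuity}
Let $\gamma^{n}$ be SLE$(\kappa;2,\dots,2)$ curves with a fixed number of force points.
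Suppose that the starting points converge to $y\in\bR$, and that each force point converges in $[-\infty,\infty]\setminus\{y\}$.
Then $\gamma^n$ converges in law in $\cX$ to the SLE$(\kappa;2,\dots,2)$ curve $\gamma$ from $y$ whose force points are the finite limits, counted with multiplicity.
\end{lem}
\begin{proof}
After translations, all the curves start at $0$.
Fix $T$, and stop the driving function at time $T$, or earlier if $|W_t|\geq L$ or if $W_t$ comes within $1/L$ of one of the force point processes of $\gamma$.
Since $0<g_t'\leq1$ and $|g_t(x)|\geq|x|$ on the unswallowed part of $\bR$, the drifts in \eqref{eq:single} are bounded and converge uniformly up to this time.
By Girsanov's theorem, the stopped laws converge in total variation.
Letting $L\to\infty$, we see that $\gamma^n[0,T]$ converges to $\gamma[0,T]$ in total variation.

It remains to show, for each $r>1$, that
\begin{equation}
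\label{eq:noreturn_finite}
	\lim_{T\to\infty}\limsup_{n\to\infty}\bP\big(\gamma^n[T,\infty)\cap\bD_r\neq\emptyset\big)=0 .
\end{equation}
Let $D_+$ be the domain to the right of the ray $\gamma$.
Choose a crosscut $\sigma$ of $D_+$, contained in some $\bD_{R_0}$, that joins $\gamma$ to $\bR$ and separates $D_+\cap\bD_r$ from $\infty$.
Given $R$, the tail $\gamma[T,\infty)$ lies outside $\bD_R$ for large $T$.
Then every path in $\bH\setminus\gamma[0,T]$ from $\sigma$ to the part of the boundary on the left of the tip leaves $\bD_R$.
So the extremal distance in $\bH$ between $g_T(\sigma)$ and $(-\infty,W_T]$ tends to infinity with $T$, and therefore $\diam\,g_T(\sigma)=o(\dist(W_T,g_T(\sigma)))$.
The same argument applies on the left.
Hence, for any $\delta>0$, with probability tending to one as $T\to\infty$, the tip $\gamma(T)$ is outside $\ol{\bD_r}$ and
\begin{equation*}
	g_T\big(\bD_r^+\setminus\gamma[0,T]\big)\subset\bigcup_{x=g_T(\pm1)}\big\{z:|z-x|\leq\delta|x-W_T|\big\}.
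\end{equation*}
This event depends only on the curve up to time $T$, so it has nearly the same probability for $\gamma^n$ when $n$ is large.
Now \eqref{eq:noreturn_finite} follows from the Markov property at time $T$ and Lemma~\ref{lem:boundary}.
\end{proof}

Combining the two kinds of estimates, we obtain transience uniformly in the number of curves.

\begin{lem}
\label{lem:noreturn}
Let $P_n\to E$ be an approximating sequence. For all $k\in I$ and $r>0$,
\begin{equation*}
	\lim_{R\to\infty}\limsup_{n\to\infty}\mathsf{P}_n\big(\gamma_k\text{ visits $\bD_r$ after leaving $\bD_R$}\big)=0 .
\end{equation*}
\end{lem}
\begin{proof}
We may assume $r>|x_k|$.
Given $\varepsilon>0$, Lemma~\ref{lem:far} provides $m>|k|$ such that $\mathsf{P}_n(\cA_{m,2r})\geq1-\varepsilon$ for all large $n$.
By Proposition~\ref{prop:known}~(2), it suffices to show the following.
For the finite multiple SLE from $(x_j)_{|j|<m}$ in a domain $D=D_{-m,m}\supset\bD_{2r}^+$, the probability in question tends to $0$ as $R\to\infty$, uniformly in $D$.

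Suppose that this fails along domains $D^i$ and radii $R_i\to\infty$.
Let $\phi^i$ be the normalized uniformizing maps.
Along a subsequence, $\phi^i$ converges on $\bD_{2r}$ to a univalent function $\phi$, and each $\phi^i(x_j)$ converges in $[-\infty,\infty]$.
Since $\phi$ is univalent near $x_k$ and the $\phi^i$ preserve the order of boundary points, the limits for $j\neq k$ differ from $\phi(x_k)$.
By Lemma~\ref{lem:continuity} and Skorokhod's theorem, we may assume that $\zeta^i=\phi^i(\gamma_k)$ converges almost surely to a ray $\zeta$ from $\phi(x_k)$.
Parametrize these curves so that the convergence is uniform.

The sets $\phi^i(\bD_r)$ lie in a fixed disc $\bD_L$.
Choose $u$ such that $\zeta$ stays outside $\bD_{L+1}$ after time $u$.
For large $i$, the curve $\gamma_k$ does not visit $\bD_r$ after time $u$.
On the other hand, for large $i$ the inverses of $\phi^i$ are univalent on $\Omega=(\bC\setminus\bR)\cup\phi((-r,r))$ and normalized at $0$, so they are locally uniformly bounded there.
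As $\zeta[0,u]$ is a compact subset of $\Omega$, for large $i$ the curve $\gamma_k$ does not leave $\bD_{R_i}$ before time $u$.
Thus the probability tends to $0$, a contradiction.
\end{proof}

\subsection{Definition of the flow lines}
\label{sect:construction}
Let $E\in\cL(\boldsymbol{x})$, and let $P$ be a real-rooted polynomial with $P(0)=1$ and the same zeros as $E$ in $\bD_{3R}$.
The function $\rmIm\log(E/P)$ is harmonic in $\bD_{3R}$ and vanishes on $(-3R,3R)$.
By the Cameron--Martin theorem, $h_E$ and $H-\frac{2}{\sqrt{\kappa}}\rmIm\log P$ are mutually absolutely continuous on $\bD_{2R}^+$.
We define the $R$-stopped curves of $h_E$ by the function in Proposition~\ref{prop:known}~(3).
They are consistent as $R$ varies.
This defines disjoint simple curves $\eta_k$, $k\in I$, which lie in $\bH$ apart from their starting points and leave every disc.

\begin{lem}
\label{lem:local}
Let $\cC_n$ be configurations with domains $D^n$.
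Suppose that, for every $R$, we have $\bD_R^+\subset D^n$ for large $n$, that the marked points in $\bD_R$ are then the $x_k$ in this disc, and that $F_{\cC_n}-\log E\to0$ uniformly on $\bD_R$.
Then the $R$-stopped curves of the finite multiple SLE in $\cC_n$ converge in total variation to those of $h_E$, for every $R$.
\end{lem}
\begin{proof}
By the Markov property of $H$, the restriction of $h_E$ to $\bD_{4R}^+$ has the law of $h_{\cC_n}+v_n$, where $v_n$ is independent of $h_{\cC_n}$, is harmonic, and vanishes on the real axis.
Its mean tends to zero by assumption, and the covariance of its random part is the difference of the Green's functions of $\bH$ and $D^n$.
Hence $v_n\to0$ in probability, uniformly on $\bD_{3R}^+$.
Multiply $v_n$ by a smooth cutoff equal to $1$ on $\bD_{2R}$ and supported in $\bD_{5R/2}$.
The Dirichlet norm of the product tends to $0$ in probability.
By the Cameron--Martin theorem, the fields converge in total variation on $\bD_{2R}^+$, and we apply Proposition~\ref{prop:known}~(3).
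\end{proof}

The same argument shows that the law of the $R$-stopped curves of $h_E$ is continuous in $E\in\cL(\boldsymbol{x})$ in total variation.

\subsection{Proof of Proposition \ref{prop:construction}}
Let $P_n\to E$ be an approximating sequence.
By Lemma~\ref{lem:local}, the $R'$-stopped curves under $\mathsf{P}_n$ converge in total variation to those of $h_E$, for every $R'$.
Apply this to the event that the $k$-th curve visits $\bD_r$ between its exits from $\bD_R$ and $\bD_{R'}$, and let $R'\to\infty$.
Lemma~\ref{lem:noreturn} then shows that the probability that $\eta_k$ visits $\bD_r$ after leaving $\bD_R$ tends to $0$ as $R\to\infty$.
Hence $\eta_k$ is almost surely a ray.

Two rays that agree until they leave $\bD_R$, and do not visit $\bD_r$ afterwards, are at distance $O(1/r)$ in $\cX$.
So the same two lemmas give $\mathsf{P}_n\to\bP_E$ weakly.
Measurability in $E$ follows from the remark after Lemma~\ref{lem:local}.

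We check the Gibbs property.
Fix $l+1<m$ with $l+1\in I$.
Let $\Theta(\eta_l,\eta_m;\cdot)$ be the law of the SLE$(\kappa;2,\dots,2)$ in $D_{l,m}$ from $x_{l+1}$ to $\infty$ with force points $x_{l+2},\dots,x_{m-1}$.
By Rad\'o's theorem and Lemma~\ref{lem:continuity}, $\Theta$ is weakly continuous on the set of pairs of disjoint rays.
Let $f$ be a bounded continuous function of the curve with index $l+1$, and $f_0$ one of finitely many curves with indices outside $(l,m)$.
For large $n$, Proposition~\ref{prop:known} gives
\begin{equation*}
	\int f f_0\,d\mathsf{P}_n=\int(\Theta f)f_0\,d\mathsf{P}_n .
\end{equation*}
All the laws involved are carried by families of disjoint rays, so this identity passes to the limit.
Thus, under $\bP_E$, the conditional law of $\eta_{l+1}$ given the curves outside $(l,m)$ is $\Theta$.
Apply this successively to the blocks $(l,m)$, $(l+1,m),\dots,(m-2,m)$.
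By Proposition~\ref{prop:known}, the resulting sequence of conditional laws is that of the finite multiple SLE in $D_{l,m}$.
\qed

\section{Proofs of Lemmas \ref{lem:readoff} and \ref{lem:identify}}
\label{sect:lemmas}
\subsection{Proof of Lemma \ref{lem:readoff}}
Let $(\eta_k)$ be an infinite SLE, and let $\cG_m$ be generated by the curves with $|k|\geq m$.
For $m'>m$, conditionally on $\cG_{m'}$, the remaining curves form a finite multiple SLE, which we realize as the flow lines of the GFF on its configuration.
Apply Lemma~\ref{lem:variance} conditionally on $\cG_{m'}$, using Proposition~\ref{prop:known}~(2), and take expectations.
We obtain, for $r\leq R$,
\begin{equation}
\label{eq:cauchy}
	\bE\big[\mathbf{1}_{\cA_{m,R}}\|F_m-F_{m'}\|_r^2\big]\leq C\big(\bP(\cA_{m,R}^{\mathrm c})+\omega(r/R)\big).
\end{equation}

\subsubsection*{The domains exhaust $\bH$}
Take $m=1$ and $R=r$ in \eqref{eq:cauchy}.
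By Fatou's lemma, $\liminf_{m'}\|F_{m'}\|_r<\infty$ almost surely on $\cA_{1,r}$.
Almost surely $\cA_{1,r}$ holds for some rational $r>0$, because rays are closed sets and $x_k\neq 0$.
By \eqref{eq:pbound}, there is therefore a random $L<\infty$ such that $p_2(Q_m)\leq L$ for infinitely many $m$.

For such $m$, the $m-1$ positive zeros of $Q_m$ lie in $(0,\phi_m(x_m))$.
Hence
\begin{equation*}
	\phi_m(x_m)\geq\rho_m:=\sqrt{(m-1)/L},
\end{equation*}
and similarly $\phi_m(x_{-m})\leq-\rho_m$ if $I=\bZ$.
So $\phi_m^{-1}$ extends by reflection to a univalent function on $\bD_{\rho_m}$ that omits the curves $\eta_{\pm m}$.
By Koebe's theorem, these curves do not meet $\bD_{\rho_m/4}$.
We conclude that, almost surely, for every $R$ the event $\cA_{m,R}$ holds for all large $m$.
In particular, each bounded set meets only finitely many curves, and $\phi_m$ converges locally uniformly on $\bC$ to the identity.

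\subsubsection*{Convergence of the polynomials}
Now take $r=1$ in \eqref{eq:cauchy}, then $R$ large, then $m$ large.
This shows that $F_m'(0)$ and $F_m''(0)$ are Cauchy in probability.
By \eqref{eq:jets}, $p_1(Q_m)$ and $p_2(Q_m)$ converge in probability.
Consider any subsequence along which they converge almost surely.
By \eqref{eq:normal}, the $Q_m$ form a normal family along it.
Since $\phi_m$ preserves the order of real points and tends to the identity, every limit function has simple zeros at the $x_k$ and no other zeros.
If $I=\bN$, all the zeros of $Q_m$ are positive.
Thus every limit function belongs to $\cL(\boldsymbol{x})$, where it is determined by $p_1$ and $p_2$.
It follows that $Q_m$ converges in probability to a random element $\widehat{E}$ of $\cL(\boldsymbol{x})$.

\subsubsection*{Identification of the law}
Along a subsequence, almost surely $Q_m\to\widehat{E}$, and hence
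\begin{equation*}
	F_m-\log\widehat{E}=\log\frac{Q_m\circ\phi_m}{\widehat{E}}+\mu\log\phi_m'\longrightarrow0
\end{equation*}
locally uniformly on $\bC$.
Let $f$ be a bounded measurable function of the $R$-stopped curves.
By the Gibbs property and Lemma~\ref{lem:local}, $\bE[f\,|\,\cG_m]\to\int f\,d\bP_{\widehat{E}}$ almost surely along this subsequence.
Taking expectations, we find that the law of the curves and $\int\bP_E\,\nu(dE)$ agree on the $R$-stopped curves for every $R$.
Hence they are equal.
\qed

\subsection{Proof of Lemma \ref{lem:identify}}
Let $P_n\to E$ be an approximating sequence, and fix $R\geq1$ and $m\geq2$.
Lemmas~\ref{lem:variance} and \ref{lem:far} give, for large $n$,
\begin{equation*}
	\int\mathbf{1}_{\cA_{m,R}}\|F_m-\log P_n\|_1^2\,d\mathsf{P}_n\leq C\Big(\frac{1+\|\log P_n\|_R}{m-1}+\omega(1/R)\Big).
\end{equation*}
The event $\cA_{m,R}$ is open, and $F_m'(0)$, $F_m''(0)$ are continuous functions of the rays.
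By Proposition~\ref{prop:construction} and lower semicontinuity, the same bound holds with $\bP_E$ and $E$ in place of $\mathsf{P}_n$ and $P_n$.
Also, $\bP_E(\cA_{m,R})\to1$ as $m\to\infty$ by Lemma~\ref{lem:readoff}.
Letting $m\to\infty$ and then $R\to\infty$, we get $\|F_m-\log E\|_1\to0$ in $\bP_E$-probability.
So $\widehat{E}$ and $E$ have the same $p_1$ and $p_2$, and they coincide.
\qed

\subsection{Proofs of Theorem \ref{thm:limit} and Corollary \ref{cor:lattice}}
If $P_n$ converges, its limit lies in $\cL(\boldsymbol{x})$ by the theorems of Laguerre and P\'olya, and Proposition~\ref{prop:construction} applies.

Conversely, suppose that $\mathsf{P}_n$ converges to a law $\bP$ on families of disjoint rays.
Choose $r$ with $\bP(\cA_{1,r})>1/2$. Then $\mathsf{P}_n(\cA_{1,r})>1/2$ for large $n$.
By Lemma~\ref{lem:variance}, there is a constant $C$ such that $\|F_1-\log P_n\|_r\leq C$ with $\mathsf{P}_n$-probability at least $1/4$.
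Since $\|F_1\|_r$ converges in law, the numbers $\|\log P_n\|_r$ are bounded, and $(P_n)$ is a normal family.
Each limit function $E$ satisfies $\bP_E=\bP$ by the first part, so it is unique by Lemma~\ref{lem:identify}.
This proves Theorem~\ref{thm:limit}.

For $x_k=k-\frac12$, the functions \eqref{eq:LP} are $e^{-az^2+bz}\cos\pi z$.
By Theorem~\ref{thm:limit}, translating the curves by $1$ replaces $E(z)$ by $E(z-1)/E(-1)$, that is, $(a,b)$ by $(a,b+2a)$.
A probability measure on the parameters is invariant under this map if and only if it is carried by $\{a=0\}$.
Finally, the polynomial with zeros $(x_k)_{-n<k\leq\lambda n}$ has $p_1\to\log\lambda$ and $p_2\to\sum_kx_k^{-2}$, so it converges to $\lambda^{-z}\cos\pi z$.
\qed

\section{Proof of Theorem \ref{thm:dyson}}
\label{sect:dyson}
It suffices to work on an interval $[0,T]$ with $T\geq1$.
We suppress $n$ where possible, and write $y_j$ for the zeros of $P_n$ and $G_t=P_{n,t}'/P_{n,t}$.
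Since $E$ has no Gaussian factor, we have
\begin{equation}
\label{eq:nogauss}
	\frac{E'}{E}(\sqrt{-1}\,y)=o(y)\quad(y\to\infty),\qquad
	\lim_{L\to\infty}\limsup_{n\to\infty}\sum_j\frac{1}{(L+|y_j|)^2}=0 .
\end{equation}
It\^o's formula and \eqref{eq:dyson} give
\begin{equation}
\label{eq:logP}
	d\log P_{n,t}(w)=-\sqrt{\kappa}\sum_j\frac{dB^{(j)}_t}{w-X^{(j)}_t}-\big(2G_t(w)^2+2\mu G_t'(w)\big)dt .
\end{equation}
Along a characteristic, that is, a solution of $dz_t=4G_t(z_t)\,dt$, it follows that
\begin{equation}
\label{eq:char}
	d\big(G_t(z_t)\big)=\sqrt{\kappa}\sum_j\frac{dB^{(j)}_t}{(z_t-X^{(j)}_t)^2}-2\mu G_t''(z_t)\,dt .
\end{equation}

\subsection{Tightness of the entire functions}
Fix $\varepsilon\in(0,1/(8T)]$.
Start a characteristic at $\sqrt{-1}\,y$, and stop it when $|G_t(z_t)|\geq\varepsilon y$.
Up to this time and time $T$, we have $|z_t-z_0|\leq y/2$ and
\begin{equation}
\label{eq:small}
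	\sum_j|z_t-X^{(j)}_t|^{-2}=\frac{|\rmIm G_t(z_t)|}{\rmIm z_t}\leq2\varepsilon .
\end{equation}
So the drift in \eqref{eq:char} is $O(1/y)$, and the rate of its quadratic variation is $O(1/y^2)$.
By \eqref{eq:nogauss}, the probability of being stopped before time $T$ tends to $0$ as $n\to\infty$ and then $y\to\infty$.

The function $-G_t$ maps $\bH$ into itself.
By the Schwarz--Pick lemma, $G_t$ is therefore bounded on each compact subset of $\bH$ up to the stopping time, uniformly in $n$.
The coefficients in \eqref{eq:logP} are then locally bounded.
By Kolmogorov's criterion and Cauchy's formula, $\log P_{n,\cdot}$ is tight as a continuous process of holomorphic functions on $\bH$.
The argument for \eqref{eq:normal}, centered at $w_0=\sqrt{-1}$, gives
\begin{equation*}
	|P_{n,t}(w)|\leq|P_{n,t}(w_0)|\exp\big(|G_t(w_0)|(|w-w_0|+|w-w_0|^2)\big).
\end{equation*}
By Vitali's theorem, $P_{n,\cdot}$ is tight as a continuous process of entire functions.
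Any limit $E_t$ is a non-zero Laguerre--P\'olya function for every $t$.
If $e^{-a_tz^2}$ is its Gaussian factor, then $|\rmIm(E_t'/E_t)(z)|\geq2a_t\rmIm z$ on $\bH$.
As $\varepsilon$ is arbitrary in \eqref{eq:small}, almost surely $a_t=0$ for all $t\leq T$.

\subsection{No particle escapes}
Fix $k$ and a large $L$.
Let $\ol{X}$ solve \eqref{eq:dyson} with the same Brownian motions and initial points $y_j+2L\mathbf{1}_{\{j>k\}}$.
By the comparison principle for Dyson's model \cite[Lemma~4.3.6]{AGZ10}, $X^{(k)}_t\leq\ol{X}^{(k)}_t$ for all $t$.
Let $z_t$ be the real characteristic of the system $\ol{X}$ with $z_0=L$, which lies in the gap to the right of the $k$-th particle.
Put
\begin{equation*}
	\Psi_t=\sum_j\big(z_t-\ol{X}^{(j)}_t\big)^{-2}.
\end{equation*}
Differentiating \eqref{eq:logP} twice in $w$, we find that the drift of $\Psi$ is
\begin{equation*}
	4\Psi_t^2-12\mu\sum_j\big(z_t-\ol{X}^{(j)}_t\big)^{-4}\leq4\Psi_t^2 .
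\end{equation*}
Hence $e^{-4t}\Psi_t$ is a supermartingale until $\Psi$ reaches $1$, and this happens before time $T$ with probability at most $e^{4T}\Psi_0$.
By \eqref{eq:nogauss}, this bound is small for large $L$, uniformly in large $n$.

As long as $\Psi\leq1$, no particle crosses $z_t$, and the coefficients in \eqref{eq:char} for the system $\ol{X}$ are bounded.
The initial value
\begin{equation*}
	\sum_{j\leq k}\frac{1}{L-y_j}-\sum_{j>k}\frac{1}{L+y_j}=-p_1(P_n)+O\big(Lp_2(P_n)\big)
\end{equation*}
is bounded in $n$.
So the supremum of $z_t$ up to this stopping time is tight, and $X^{(k)}_t<z_t$.
A lower bound is obtained symmetrically.
Thus $\sup_{t\leq T}|X^{(k)}_t|$ is tight.

The paths $X^{(k)}$ are then tight in $C[0,T]$.
Indeed, if along a sequence with $P_{n,\cdot}\to E_\cdot$ they were bounded but not equicontinuous, then by the intermediate value theorem some $E_t$ would vanish on an interval.
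The curves are tight by Proposition~\ref{prop:construction}.

\subsection{Passage to the limit}
By Skorokhod's theorem, we may assume that all the objects converge almost surely along a subsequence.
The limiting curves $\eta_k$ have law $\bP_E$.
By Lemma~\ref{lem:readoff} and the openness of $\cA_{m,R}$, for each $R$ there is $m$ such that, for all large $n$, no curve $\gamma^n_j$ with $|j|\geq m$ meets $\bD_R$.

The inverse Loewner map $f^n_t$ is the time-$t$ map of the equation $\dot{w}_s=-2G_{t-s}(w_s)$.
These vector fields converge locally uniformly on $[0,t]\times\bH$.
The flows are contractions of the hyperbolic metric and move a fixed point at a bounded rate, so they stay in compact subsets of $\bH$.
Hence $f^n_t$ converges locally uniformly to the inverse $f_t$ of the solution $g_t$ of \eqref{eq:infinite}, and $f_t$ is continuous in $t$.
In particular, $f_t(\bH)$ is the Carath\'eodory limit of the domains $f^n_t(\bH)$.
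By \cite{KK21}, the latter are the complements of initial segments of the curves $\gamma^n_k$.

Fix $t\leq T$ and $w\in\bH$.
Seen from $f^n_t(w)$, the harmonic measure of the part of the boundary to the right of the $k$-th tip is $\frac1\pi\arg(w-X^{(k)}_t)$.
As the particles remain bounded, it stays away from $0$ and $1$.
Along a further subsequence, each initial segment converges either to a bounded initial segment of $\eta_k$ or to the whole ray.
In the second case, $f_t(w)$ lies strictly on one side of $\eta_k$.
To reach the boundary on the other side of the tip, a Brownian motion from $f^n_t(w)$ must hit the remaining part of $\gamma^n_k$, which tends to $\infty$.
The harmonic measure above would then tend to $0$ or $1$, which is impossible.

Only finitely many curves meet each disc, so we conclude that
\begin{equation*}
	f_t(\bH)=\bH\setminus\bigcup_k\eta_k(0,s_k(t)]
\end{equation*}
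with finite $s_k(t)$.
These times are determined by $f_t$, and they are non-decreasing and continuous because $f_t(\bH)$ decreases continuously.
The slits converge uniformly, so by the Beurling estimate the harmonic measures above converge to those of the limit domain, for every $w$.
This shows that $g_t$ sends the $k$-th tip to $X^{(k)}_t$.
Distinct tips are distinct prime ends, so the limiting particles never collide.

By Hurwitz's theorem, every zero of $E_t$ is a limit of zeros of $P_{n,t}$.
Their indices are bounded, since the particle with index $1$ is bounded and so is the number of zeros in any compact set.
Thus the zeros of $E_t$ are exactly the $X^{(k)}_t$, and they are simple.
Consequently, the drift $2(P_{n,t}''/P_{n,t}')(X^{(k)}_t)$ converges uniformly on $[0,T]$, and the stochastic equation in \eqref{eq:infinite} passes to the limit.
The independence of the future increments of the Brownian motions from the past of $(E_t)$ is preserved as well.
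\qed

\end{document}
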